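\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}

\title[Failure of $H^1$ scattering for short-range NLS]{Failure of $H^1$ scattering for defocusing mass-subcritical NLS\\ with short-range nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that defocusing nonlinear Schr\"odinger equations with a short-range mass-subcritical power are in general not asymptotically complete in the energy space. For $n\geq 15$, $\frac 2{n-5}<p<\frac 4{n+4}$ and $\frac 2p\notin\N$, we construct solutions of $i\partial_tu+\Delta u=u|u|^p$, arbitrarily small in $H^1(\R^n)$, that scatter in $L^2$ but not in $H^1$. All but an arbitrarily small part of their energy moves to infinite frequency. In particular the weight cannot be removed from the $H^1$ scattering theorem of Burq, Georgiev, Tzvetkov and Visciglia.
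\end{abstract}

\maketitle

\section{Introduction}

We study the large time behavior of finite energy solutions to the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\begin{cases}
i\partial_t u+\Delta u-u|u|^p=0,\quad (t,x)\in\R\times\R^n,\\
u(0,\cdot)=\varphi\in H^1(\R^n).
\end{cases}
\end{equation}
For energy-subcritical $p$ there is a unique global solution $u_\varphi$. It conserves the mass and the energy
$$E(u)=\frac12\int_{\R^n}|\nabla u|^2dx+\frac1{p+2}\int_{\R^n}|u|^{p+2}dx$$
(see \cite{c}). The equation is asymptotically complete in the energy space if
\begin{equation}\label{ac}
\forall\varphi\in H^1(\R^n)\quad\exists\varphi_+\in H^1(\R^n)\ \hbox{ s.t. }\ \|u_\varphi(t)-e^{it\Delta}\varphi_+\|_{H^1(\R^n)}\overset{t\to\infty}\longrightarrow0.
\end{equation}
This property holds for energy-subcritical $p>\frac4n$ by \cite{gv}, \cite{n1}, and for $p=\frac4n$ by the work of Dodson (see \cite{do} for $n\ge3$). It fails in the long-range case $p\le\frac2n$ (see \cite{barab}).

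In the remaining short-range mass-subcritical case $\frac2n<p<\frac4n$, the deterministic theory relies on decay of the data. Let $\Sigma_n$ be the space of those $\varphi\in H^1(\R^n)$ with $|x|\varphi\in L^2(\R^n)$. Tsutsumi and Yajima \cite{ty} proved that data in $\Sigma_n$ scatter in $L^2$. Burq, Georgiev, Tzvetkov and Visciglia \cite{bgtv} showed that for such data $L^2$ scattering implies $H^1$ scattering. Hence
\begin{equation}\label{bg}
\forall\varphi\in\Sigma_n\quad\exists\varphi_+\in H^1(\R^n)\ \hbox{ s.t. }\ \|u_\varphi(t)-e^{it\Delta}\varphi_+\|_{H^1(\R^n)}\overset{t\to\infty}\longrightarrow0,\quad\hbox{provided that }\frac2n<p<\frac4n.
\end{equation}
From the Strauss exponent on, one even has scattering in $\Sigma_n$ (see \cite{ts}, \cite{cw}, and \cite{bfgv} for a recent criterion). Shen and Wu \cite{sw} obtained $L^2$ scattering, in a range of dimensions and powers, with weights of order less than one.

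Much less is known without weights. Nakanishi \cite{n2} proved for $n\ge3$ that every $\varphi_+\in H^1(\R^n)$ is the $H^1$ scattering state of some solution. Scattering holds almost surely for suitable random data (see \cite{bt}, \cite{sw}). On the other hand the scattering map has limited smoothness in $L^2$ (see \cite{lee}). To our knowledge it has been open, even for small data, whether \eqref{ac} holds for $\frac2n<p<\frac4n$. We show that in general it does not.

\begin{theorem}\label{main}
Assume
\begin{equation}\label{range}
n\geq15,\qquad \frac2{n-5}<p<\frac4{n+4},\qquad\frac2p\notin\N.
\end{equation}
Then \eqref{ac} is false. Moreover there are data $\varphi$, arbitrarily small in $H^1(\R^n)$, such that $e^{-it\Delta}u_\varphi(t)$ has no limit in $H^1(\R^n)$ as $t\to\infty$.
\end{theorem}

The interval in \eqref{range} is contained in $(\frac2n,\frac4n)$, and the ratio of the two lengths tends to one as $n\to\infty$. Theorem \ref{main} is a consequence of the following more precise result.

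\begin{theorem}\label{loss}
Assume \eqref{range} and let $\Lambda,\ep>0$. There exist $\varphi,\varphi_+\in H^1(\R^n)$ such that
$$\|u_\varphi(t)-e^{it\Delta}\varphi_+\|_{L^2(\R^n)}\overset{t\to\infty}\longrightarrow0,\qquad \|\varphi\|_{L^2(\R^n)}+\|\varphi_+\|_{H^1(\R^n)}\le\ep,\qquad\sup_{t\geq0}\big|\|\nabla u_\varphi(t)\|_{L^2(\R^n)}-\Lambda\big|\le\ep.$$
\end{theorem}

Indeed, the only possible $H^1$ limit of $e^{-it\Delta}u_\varphi(t)$ is $\varphi_+$, while $\|\nabla(u_\varphi(t)-e^{it\Delta}\varphi_+)\|_{L^2}\ge\Lambda-2\ep$ for all $t\geq0$. Thus neither \eqref{bg} nor the implication from $L^2$ to $H^1$ scattering in \cite[Theorem 1.2]{bgtv} extends to all data in $H^1(\R^n)$. By interpolation our solutions scatter in $H^s$ for every $s<1$. The missing energy is therefore carried to infinite frequency by a vanishing amount of mass.

We obtain Theorem \ref{loss} by a Gronwall argument from the next result, whose proof takes up most of the paper. We write $F(z)=z|z|^p$, and $\Pi_N$ for the Fourier projection on $\{|\xi|\le N\}$.

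\begin{theorem}\label{approx}
Assume \eqref{range} and let $\Lambda>0$. There is $\nu>0$ such that for every $\ep>0$ one can find $N_*\geq1$, $U_+\in H^1(\R^n)$ and $U\in C([1,\infty);L^2)\cap L^\infty_{loc}([1,\infty);H^1)$ with
\begin{gather}
\int_1^t\|U(s)\|_{L^\infty}^pds\le1+\ep\log t,\qquad\int_1^\infty t^\nu\|i\partial_tU+\Delta U-F(U)\|_{L^2}\,dt\le\frac\ep{N_*},\label{A1}\\
\sup_t\|U(t)\|_{L^2}\le\ep,\qquad\|\nabla\Pi_{N_*}U(1)\|_{L^2}\ge\Lambda-\ep,\qquad\liminf_{t\to\infty}\|\nabla U(t)\|_{L^2}\le\Lambda+\ep,\label{A2}\\
\|U(t)-e^{it\Delta}U_+\|_{L^2}\overset{t\to\infty}\longrightarrow0,\qquad\|U_+\|_{H^1}\le\ep.\label{A3}
\end{gather}
\end{theorem}

Let us describe the construction. The energy is stored in a wave packet of speed $N$ and mass of order $N^{-2}$. The packet is split in two halves, which are then turned until they meet almost at a right angle. A resonant interaction converts them into one packet of speed about $\sqrt2N$ and one that is almost at rest. Each half is turned through many small angles, by interactions with slow waves, so that little energy is spent. We call all these interactions \emph{collisions}. The procedure is repeated forever.

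Since the nonlinearity is short-range, a freely dispersing packet would soon stop interacting. We prevent this with interactions of a second type, called \emph{lenses}. In a lens the packet crosses the interference pattern of two slow waves and is refocused in one direction. These slow waves are much heavier than the packet, yet their masses and energies are summable. They come from very far away, which is what a weight would forbid. A lens contributes $O(1)$ to $\int\|U\|^p_{L^\infty}dt$, but it allows the time to be multiplied by a large factor. For this reason errors are amplified only by a factor $t^{o(1)}$, while geometric optics is accurate to a negative power of $t$.

Several ingredients come from earlier work. Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} used resonant rectangles, and heteroclinic orbits between their diagonals, to move energy to high frequencies for the cubic NLS on $\T^2$. Lemma \ref{hetero} below is an analogue of their orbit for a non-polynomial power. See also \cite{cf}, and \cite{hptv} for an infinite cascade on $\R\times\T^2$. For multiphase geometric optics we refer to \cite{cds}. The two interactions are modelled on frequency mixing and Bragg diffraction in optics (see \cite{boyd}). The passage from Theorem \ref{approx} to Theorem \ref{loss} follows the backward compactness scheme of \cite{merle}, \cite{n2}.

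We conclude the introduction with what is not proved here. The restrictions in \eqref{range} come from the geometry of the construction, and we do not claim that they are sharp. In particular we obtain no result for $n\le14$. We also do not decide whether every $H^1$ solution scatters in $L^2$.

\section{Free waves and resonant rectangles}\label{sec2}

From now on we assume \eqref{range}, so that $p<\frac14$. The differential of $F$ is H\"older continuous of order $p$. We shall use two elementary inequalities:
\begin{gather}
\big|\mathrm{Im}\big((F(z+z')-F(z))\bar z'\big)\big|\le C|z|^p|z'|^2,\qquad z,z'\in\C,\label{el1}\\
\|F(u+e)-F(u)\|_{L^2}\le C(\|u\|_{L^2}+\|e\|_{L^2})^p\,\|e\|_{L^\infty}^p\|e\|_{L^2}^{1-p}.\label{el2}
\end{gather}
The first is clear if $|z'|\le2|z|$. Otherwise we use that $F(z')\bar z'$ is real and that $|F(z+z')-F(z')|+|F(z)|\le C|z'|^p|z|\le C|z|^p|z'|$. The second follows from $|F(u+e)-F(u)|\le C(|u|+|e|)^p|e|$ and the H\"older inequality.

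\subsection{Waves}
A \emph{beam} is a pair $(q,W)$ of real affine functions of $t$, called center and width, such that either $W(0)\ne0$ or $W(t)=t$. In the second case the beam is \emph{conical}. A positive zero of $W$ is a \emph{focus}. The label and the phase of the beam are
$$X=\frac{x-q(t)}{W(t)},\qquad S=\frac{\dot W}{4W}(x-q)^2+\frac{\dot q}2(x-q)+\frac{\dot q^2t}4,\qquad x\in\R,$$
with the convention that $\frac\pi2$ is subtracted from $S$ after the focus. Then $\partial_tS+(\partial_xS)^2=0$. Let $h(t)=-\frac1t$ for a conical beam and $h(t)=\frac t{W(0)W(t)}$ otherwise, so that $\dot h=W^{-2}$. We define the unitary operators
$$\mathcal W(t)A=e^{iS}|W|^{-\frac12}A(X),\qquad\mathcal U(t)=\mathcal W(t)e^{ih(t)\partial_X^2}.$$
By the pseudo-conformal and Galilean symmetries, $\mathcal U(t)A$ is a free wave for $t>0$. The same formula holds on both sides of the focus, as one checks on Gaussians. For a conical beam, the explicit formula for $e^{it\Delta}$ gives
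\begin{equation}\label{con}
S=\frac{(x-q(0))^2}{4t},\qquad|\widehat{\mathcal U(t)A}(\xi)|=\sqrt2\,|A(2\xi-\dot q)|.
\end{equation}
For a non-conical beam with $\dot q=0$ we get, by computing at $t=0$,
\begin{equation}\label{noncon}
\|\partial_x\mathcal U(t)A\|_{L^2}\le|\dot W|\,\|XA\|_{L^2}+|W(0)|^{-1}\|\partial_XA\|_{L^2}.
\end{equation}

A \emph{wave} $w$ consists of one beam for each coordinate of an orthonormal frame of $\R^n$. Its label $X_w\in\R^n$ collects the $n$ labels, and its phase $S_w$ is the sum of the $n$ phases. We set $J_w=\prod|W_i|$, and we denote by $\mathcal W_w,\mathcal U_w$ the tensor products of the operators above. By \eqref{con}, a plane carrying two conical beams has no preferred axes. To an amplitude $A_w(t,X)$ we associate the physical amplitude
$$a_w(t,x)=J_w(t)^{-\frac12}A_w(t,X_w(t,x)),\qquad\hbox{so that}\quad \mathcal W_wA_w=a_we^{iS_w}.$$

\subsection{Rectangles}
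Four waves $w_{jl}$, $j,l\in\{0,1\}$, form a \emph{rectangle} if the coordinates split as $x=(x',x'')$, where the beams in $x'$ depend only on $j$ and the beams in $x''$ depend only on $l$. Their phases have the form $P_j(t,x')+Z_l(t,x'')$. For $(j,l)\in\Z^2$ let $S_{jl}=(1-j)P_0+jP_1+(1-l)Z_0+lZ_1$. Then
\begin{equation}\label{div}
d_{jl}:=\partial_tS_{jl}+|\nabla S_{jl}|^2=(j^2-j)|\nabla(P_1-P_0)|^2+(l^2-l)|\nabla(Z_1-Z_0)|^2.
\end{equation}
Hence, where the two gradients do not vanish, only the four original phases are resonant. We denote averages over angles by $\oint$. For $a\in\C^4$ and $(j,l)\in\Z^2$ we set
$$F_{jl}(a)=\oint F\big(a_{00}+a_{10}e^{i\phi_1}+a_{01}e^{i\phi_2}+a_{11}e^{i(\phi_1+\phi_2)}\big)e^{-i(j\phi_1+l\phi_2)}d\phi_1d\phi_2.$$
These functions are $C^1$ and homogeneous of degree $p+1$. They are equivariant under the gauge transformations $a_{jl}\mapsto e^{i(\phi+j\phi'+l\phi'')}a_{jl}$. Moreover
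\begin{equation}\label{van}
F_{jl}(a)=0\ \hbox{ if }a_{00}=a_{01}=0\hbox{ and }j\ne1,\qquad F_{jl}(a)=0\ \hbox{ if }a_{10}=a_{11}=0\hbox{ and }j\ne0,
\end{equation}
and the same holds with the roles of the two indices exchanged.

We need two facts on the resonant system $i\dot a_{jl}=F_{jl}(a)$, $j,l\in\{0,1\}$. The first is proved in the Appendix.

\begin{lemma}\label{hetero}
For every small $\delta>0$ the resonant system has a solution $a_{10}=a_{01}=\alpha$, $a_{00}=a_{11}=\beta$ with $\alpha(0)=1$, $|\beta(0)|=\delta^2$ and $|\alpha|^2+|\beta|^2$ constant, and there are times $1\le D'<D''\le C|\log\delta|$ such that
$$|\alpha(D')|=|\beta(D')|,\qquad|\alpha(D'')|=\delta^2,\qquad|\beta(D'')|=1.$$
\end{lemma}

The second fact concerns the regime in which $a_1=(a_{10},a_{11})$ is much smaller than $a_0=(a_{00},a_{01})$. Write $F_j=(F_{j0},F_{j1})$. By gauge invariance $F_{0l}(a_0,0)$ is a real multiple of $a_{0l}$. Differentiating under the integral we find $D_{a_1}F_0(a_0,0)=0$, $D_{a_0}F_1(a_0,0)=0$ and
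$$D_{a_1}F_1(a_0,0)=\mathcal L(a_0)=\begin{pmatrix}\Omega&\Gamma\\\bar\Gamma&\Omega\end{pmatrix},\qquad(\Omega,\Gamma)=\Big(1+\frac p2\Big)\oint|a_{00}+a_{01}e^{i\phi}|^p\,(1,e^{i\phi})\,d\phi.$$
By the H\"older continuity of $DF$,
\begin{equation}\label{heavy}
|D_{a_1}F_1(a)-\mathcal L(a_0)|+|D_{a_0}F_1(a)|+|D_{a_1}F_0(a)|\le C|a_1|^p,\qquad|\mathcal L(a_0)-\mathcal L(a_0')|\le C|a_0-a_0'|^p.
\end{equation}
We denote by $\Omega_*,\Gamma_*$ the values of $\Omega,\Gamma$ at $a_0=(1,1)$. Since $|1+e^{i\phi}|$ is an increasing function of $\cos\phi$, we have $\Gamma_*>0$.

\section{The network of waves}\label{sec3}

In this section we construct a countable family of waves. They are grouped in rectangles, which we call \emph{vertices}. Each vertex is a lens or a collision and takes place at a given time. The amplitudes will be chosen in Section \ref{sec4}.

We write $x=(y,\zeta,z)\in\R^2\times\R^2\times\R^r$ with $r=n-4$. The packet moves fast in $y$ and is kept thin in $z$. The variable $\zeta$ serves to keep unrelated waves apart. Let $m=\lceil\frac2p\rceil$ and $b=\frac1r(\frac2p-4)$. By \eqref{range},
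\begin{equation}\label{num}
\frac{(m-1)p}2<1<\frac{mp}2,\qquad m\le r-1,\qquad\frac12<b<1.
\end{equation}
We fix $\sigma>0$ such that
\begin{equation}\label{sig}
(1+\sigma)\Big(m-\frac2p\Big)+\frac{2\sigma}p\le1-\sigma.
\end{equation}
Let $Q=\{|X_y|\le1\}\times[-1,1]^{n-2}$ and $Q'=\{|X_y|\le2\}\times[-1,1]^{n-2}$. The network is divided into generations $k\ge k_0$, with parameters
\begin{gather*}
\theta_k=\frac\pi{4k^2},\qquad\delta_k=k^{-3},\qquad N_{k_0}=2^{k_0/2},\qquad N_{k+1}=\sqrt2\cos(\theta_k/2)N_k,\\
\mu_k=\frac{4\Lambda^2}{|Q|}2^{-k},\qquad\lambda_k=N_k^{-(1+\sigma)(\frac{mp}2-1)}.
\end{gather*}
The integer $k_0$ is large and is chosen last. The symbol $o(1)$ refers to $k_0\to\infty$. In particular $\frac14N_k^2\mu_k|Q|=\Lambda^2+o(1)$ uniformly in $k$.

Within generation $k$ we drop the index from $\theta,\delta,N,\lambda$. We write $Y\preceq Y'$ for $Y\le k^CY'$, and $Y\approx Y'$ for $Y\preceq Y'\preceq Y$. The constants $C,c>0$ never depend on $k$ or $k_0$. Since $N$ grows exponentially, any factor $k^C$ is absorbed by a factor $N^{-c}$.

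\subsection{The times and the motion in $y$}
Generation $k$ starts with one packet, which moves in the $y$-plane with speed $N_k$. Its velocity in $y$ changes only at collisions. The lens times are grouped in \emph{cycles} of $r$ consecutive times, and the $i$-th lens of a cycle acts on $z_i$. A generation has two parts.

The first part consists of $k^3$ cycles. Each of its times is $k$ times the preceding vertex time.

The second part starts at a time $t_0$, again $k$ times the preceding one. We measure angles from a unit vector $e$, chosen so that the velocity of the packet has angle $-\frac\theta2$.
\begin{itemize}
\item \emph{Splitting.} At time $t_0$ the packet splits in two branches, with speed $N$ and angles $\pm\frac\theta2$.
\item \emph{Turning.} At each time $t_j=t_0(2+j\theta^3)$, $1\le j\le k^2+1$, both branches undergo a collision. They leave it with speed $N$ and angles $\pm(\frac\theta2-j\theta)$.
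\item \emph{Merging.} After the last turn the angles are $\mp(\frac\pi4+\frac\theta2)$. The branches are symmetric with respect to an axis parallel to $e$, at distance $Nt_0(\frac\theta2+O(\theta^2))$ from it. Hence they meet after a further time comparable to $\theta t_0$. There they merge into one packet with velocity $N_{k+1}e$, and the generation ends.
\end{itemize}
Between two consecutive collision times of a generation we place two cycles of equally spaced lens times. At each of these times there is one lens on each branch.

To start the construction we place a fictitious cycle before generation $k_0$, with ratio $k_0$ and last time $\exp(k_0^4\log k_0)$. It is used only to define the first beams. Generation $k$ has $O(k^3)$ vertices, of which $O(k^2)$ are collisions. Consecutive vertex times $s<s'$ satisfy $s'\approx s'-s\approx s$. Every vertex time $T$ of generation $k$ satisfies
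\begin{equation}\label{logT}
ck^4\log k\le\log T\le Ck^4\log k.
\end{equation}
In particular $N=T^{o(1)}$, and there are $O(\log t)$ vertices before time $t$.

To each segment of the path of the packet between consecutive vertices we attach a wave, called a \emph{carrier}. Like every wave, it is defined for all $t>0$. Its beams in $y$ are conical, and their center is the uniform motion along that segment.

In a splitting or a turning, a velocity $K$ produces a velocity $K'$ with $|K'|=|K|$. The four waves $w_{10},w_{11},w_{00},w_{01}$ of the collision then have $y$-velocities
$$K,\qquad K',\qquad\tfrac12(K-K'),\qquad\tfrac12(K'-K).$$
Here $w_{10}$ is the incoming carrier and $w_{11}$ is outgoing. In the splitting $w_{10}$ also goes on, as the carrier of one branch. In the merging, $w_{10}$ and $w_{01}$ are the incoming carriers, $w_{11}$ is the outgoing one, and $w_{00}$ has velocity $-\sqrt2N\sin(\theta/2)e$.

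In all cases the four velocities are the corners of a rectangle. The four waves are conical in $y$, and their centers coincide at the collision time. They have the same beams in $(\zeta,z)$. Thus they form a rectangle in the sense of Section \ref{sec2}. Those among them that are not carriers have speed $O(\theta N)$ in $y$ and are called \emph{partners}.

\subsection{The beams in $\zeta$ and $z$}
To each lens of generation $k$, at time $s$, we attach a point $(s,\zeta)$ with $|\zeta|\le k^Bs$. The constant $B$ and the points will be chosen in Lemma \ref{sep}. The two lenses that immediately follow a splitting share their point, and so do the two that immediately precede a merging. Between two consecutive lenses on the path of the packet, the beams in $\zeta$ are conical. Their center is the affine function $\ell(t)$ whose graph contains the two points. We call $\ell$ a \emph{line}.

The beams of the carriers in $z_i$ have center $0$ and are the same on both branches. They are the affine pieces of a continuous function $W_i(t)$. This function has corners at the lens times that act on $z_i$, and it has one zero $f$ between two consecutive corners $s<s'$. Thus
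$$|W_i(s')|=|W_i(s)|\,\frac{s'-f}{f-s}.$$
Define the standard width $\rho(t)=N^{O(1)}t^b$ by
\begin{equation}\label{rho}
t\,\big(\mu_kt^{-4}\rho(t)^{-r}\big)^{\frac p2}=\lambda.
\end{equation}
We set $W_i=\rho$ at the first corner, and we choose the foci successively by the following rules.

Call the interval $(s,s')$ \emph{special} if it contains a collision time $t_*$ and $i\in\{1,\dots,m-1,r\}$. In that case we take $f=t_*+i\tau_*$, where $\tau_*\approx t_*N^{-1-\sigma}$ is fixed in \eqref{D} below. On any other interval we require $\rho(s')\le|W_i(s')|\le2\rho(s')$. Two consecutive intervals are never both special, hence $|W_i|\approx\rho$ at all corners, with uniform constants. On a non-special interval the admissible $f$ therefore fill a segment of length $\approx s$. We choose $f$ in this segment at distance $\succeq s$ from all vertex times and from all foci already chosen.

Consequently the waves of a collision have $m$ foci near $t_*$, with gaps comparable to $\tau_*$. Any other carrier has at most $m-1$ foci near each collision time, because the special directions include both $1$ and $r$. Apart from these clusters, the foci of a carrier are at mutual distances $\succeq s$.

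The \emph{window} of a vertex $v$ at time $t_v$ is $I_v=[t_v(1-k^{-B'}),t_v(1+k^{-B'})]$. We fix $B'$ so large that windows at different times are disjoint, and that on the window of a lens the widths of its two carriers vary by a factor at most $2$.

Consider a collision at time $t_*$, and let $J$ be the common value of $J_w$ for its waves. Let $D',D''$ be given by Lemma \ref{hetero} with $\delta=\delta_k$. Set $(\mu,D)=(\mu_k,D')$ for the splitting and $(\mu,D)=(\mu_k/2,D'')$ otherwise. We fix $\tau_*$ by the condition
\begin{equation}\label{D}
\int_{I_v}(\mu/J)^{\frac p2}dt=D.
\end{equation}
By \eqref{rho} and \eqref{num}, the integral is $\approx\lambda(t_*/\tau_*)^{\frac{mp}2-1}$ for $\tau_*\le t_*/N$, and it is continuous in $\tau_*$. Since $1\le D\le C\log k$, there is a solution $\tau_*\approx t_*N^{-1-\sigma}$.

\subsection{The lenses}
Consider a lens at time $s$ that acts on $z_i$. Its incoming and outgoing carriers $w_{10},w_{11}$ differ only in the variables $x''=(\zeta,z_i)$, and their labels coincide at time $s$. We complete the rectangle with two waves $w_{00},w_{01}$, called \emph{needles}. Their beams in $x''$ are those of $w_{10}$ and $w_{11}$ respectively.

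Let $\tau=sN^{-\sigma}$, and choose the axis $y_1$ along the velocity of the packet. In $y$ the needles are at rest, centered at the position of the packet at time $s$. They have constant widths $N\tau/4$ in $y_1$ and $s$ in $y_2$. In $z_j$, $j\ne i$, they have center $0$, width $W_j(s)$ at time $s$, and focus $s-(3+j)\tau$.

Fix a smooth $\eta:\R\to[0,1]$, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. We define the mass parameter $M$ of the needles by
\begin{equation}\label{kappa}
\kappa(t)=\Gamma_*\Big(\frac M{J_{00}(t)}\Big)^{\frac p2}\eta\Big(\frac{4(t-s)}\tau\Big)^p,\qquad\int\kappa(t)\,dt=\frac\pi2-\delta.
\end{equation}
Then $M$ is comparable to $J_{00}(s)\tau^{-2/p}$. We have $J_{00}(s)=\frac14N^{1-\sigma}J_{10}(s)$, and $J_{10}(s)\approx\mu_k(s/\lambda)^{2/p}$ by \eqref{rho}. Hence $M\approx\mu_kN^{1-\sigma}(N^\sigma/\lambda)^{2/p}$, and \eqref{sig} gives
\begin{equation}\label{M}
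\mu_k\le M\le N^{-\sigma}.
\end{equation}

\subsection{Two properties of the network}
Let $T_w$ be the time of the first vertex of the wave $w$. We set $V_w=(M/J_w)^{p/2}$ for a needle and $V_w=(\mu_k/J_w)^{p/2}$ otherwise.

We shall switch the nonlinearity off at the times when geometric optics is not accurate. Let $\gamma>0$ be a small constant, to be fixed in Section \ref{sec5} before $k_0$. Let $\mathcal O$ be the union of the intervals $[f-f^{1-\gamma},f+f^{1-\gamma}]$ over the foci $f$ of all waves. We denote by $\omega_w$ the indicator function of $[T_w^{1-\gamma},T_w^{1+\gamma}]\setminus\mathcal O$.

\begin{lemma}\label{int}
If $w$ is a needle, then $\int_0^\infty V_w\,dt\le C$. If $w$ belongs to a collision at time $t_*$, then the integral of $V_w$ over $\{t>0:|t-t_*|\ge t_*N^{-1-\sigma/2}\}$ is at most $N^{-c}$. For all other waves $\int_0^\infty V_w\,dt\le N^{-c}$. Finally, for some $c>0$ independent of $\gamma$, every wave satisfies
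\begin{equation}\label{off}
\int_1^\infty(1-\omega_w)\,t^{c\gamma}\,V_w\,dt\le T_w^{-c\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T=T_w$ and let $f_1,\dots,f_r\approx T$ be the foci of $w$. If $w$ is not a needle, \eqref{rho} gives
$$V_w(t)\approx\frac\lambda T\Big(\frac Tt\Big)^{2p}\prod_{j=1}^r\Big(\frac T{|t-f_j|}\Big)^{\frac p2}.$$
This is integrable at $0$ and at infinity. By \eqref{num}, a cluster of at most $m-1$ foci contributes $\preceq\lambda$ to the integral. A cluster of $m$ foci contributes $\preceq\lambda N^{(1+\sigma/2)(\frac{mp}2-1)}\le N^{-c}$ on the set in the statement.

For a needle we have $V_w\le C\tau^{-1}\prod_{j\ne i}(\tau/|t-f_j|)^{p/2}$ on $I_v$. The integral of this function is bounded, since the $f_j$ are $\tau$-separated and $(r-1)p/2>1$. Outside $I_v$ we have
$$V_w\preceq\frac1\tau\Big(\frac\tau{t+T}\Big)^{\frac{(r-1)p}2}\Big(\frac Tt\Big)^p\Big(\frac T{|t-f_i|}\Big)^{\frac p2},$$
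and the integral is at most $N^{-c}$.

The foci of any wave are $TN^{-2}$-separated. The formulas above thus give $\int_t^{2t}V_w^2\le N^C/t$ for all $t$. Moreover $|\mathcal O\cap[t,2t]|\le Ct^{1-\gamma}\log t$. By the Cauchy--Schwarz inequality and a dyadic sum, the integral of $V_w$ over $\mathcal O\cap[T^{1-\gamma},T^{1+\gamma}]$ is at most $T^{-\gamma/4}$. Finally $V_w\le N^CT^{-1}(T/t)^{2p}$ for $t\le T^{1-\gamma}$, and $V_w\le N^CT^{-1}(T/t)^{rp/2}$ for $t\ge T^{1+\gamma}$. Since $2p<1<rp/2$, we get \eqref{off}.
\end{proof}

The \emph{tube} of $w$ is the set of $(t,x)$ such that $X_w\in Q_w$. Here $Q_w=[-4,4]^n$ for a needle, and $Q_w=\{|X_y|\le2\}\times[-4,4]^{n-2}$ otherwise.

\begin{lemma}\label{sep}
The constant $B$ and the points $(s,\zeta)$ can be chosen so that:
\begin{enumerate}
\item the slopes of distinct lines differ by at least $20$;
\item if the tubes of two distinct waves meet at a time $t>0$, then both waves belong to a vertex $v$ with $t\in I_v$;
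\item in a lens at time $s$, the tubes of a carrier and a needle meet only if $|t-s|\le2\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the points independently, with $\zeta$ uniformly distributed in the disc of radius $k^Bs$. In this part of the proof the constants do not depend on $B$. Let $\ell$ be a line of generation $k$, defined by points at times $s_1<s_2$. Let $\ell'\ne\ell$ be defined by points at times at most $s_2$. If the two lines share a defining point, we exclude from what follows the times $t$ in the corresponding window. The function
$$\Delta(t)=\frac{\ell(t)-\ell'(t)}{t+s_2}$$
is affine in the variable $\frac t{t+s_2}\in[0,1]$, with slope at most $k^{B+C}$.

For fixed $t$, one of the two points of $\ell$ is not a point of $\ell'$ and enters $\Delta(t)$ with a coefficient of size at least $k^{-C}/s_2$. Hence $|\Delta(t)|\le40$ has probability at most $k^{C-2B}$. Using a net of $k^{B+C}$ times, we see that $\inf|\Delta|<20$ has probability at most $k^{C-B}$. There are $O(k^7)$ such pairs of lines for each $k$. If $B$ is large, then with positive probability $|\Delta|\ge20$ for all pairs. We fix such a choice.

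Letting $t\to\infty$ we get (1). The tubes have radius less than $6t$ in $\zeta$. So two tubes can meet only if they lie on the same line, or if their lines share a defining point and $t$ is in the corresponding window.

It remains to consider the waves on the lines through one defining point, and we look at their projections on the $y$-plane. A needle projects on a fixed set of diameter $O(N\tau)$. Needles of different lenses are at distance $\succeq NT$, where $T$ is the time of the point, so they are disjoint. Any other wave projects on a disc of radius $2t$ in uniform motion. These lines contain at most one collision. Hence there is either a single disc, or there are the four discs of that collision. In the second case the relative speeds are $\succeq N$, so two different discs meet only in the window of the collision. This window is disjoint from those of the lenses. Two waves that project on the same disc are the carriers of a lens.

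Each needle is centered on the path of one disc, and it meets that disc only for $|t-s|\le2\tau$, where $s$ is the time of its lens. At such times, by the condition on the lines, only the two carriers of that lens are concerned. We claim that the other discs stay at distance $\succeq N(t+T)$ from the needle. The needle is at distance $\approx NT$ from the collision point, and all discs have speed $\approx N$. The straight paths of the other discs form angles $\succeq1$ with the path that contains the needle, with one exception, and this gives the claim. The exception is the partner in a merging, for a needle that follows the merging. There the needle is centered at least $N_{k+1}t_*$ ahead of the collision point in the direction $e$. The partner moves in the direction $-e$ with a speed $K_0$ comparable to $\theta N$. The distance of the centers is at least $(N_{k+1}-K_0)t_*+K_0t$, and the claim holds again. This proves (2) and (3).
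\end{proof}

\section{The amplitudes}\label{sec4}

We look for amplitudes $A_w(t,X)$, $t\ge1$, supported in $Q_w$. On the window of a vertex its four waves have the same cutoff $\omega$, and we require
\begin{equation}\label{sys}
i\partial_tA_{jl}(t,X)=\omega\,J_{jl}^{\frac12}F_{jl}(a(t,x)),\qquad X=X_{jl}(t,x),\quad j,l\in\{0,1\}.
\end{equation}
Outside the windows of its vertices a wave must satisfy $i\partial_tA_w=\omega_wJ_w^{-p/2}F(A_w)$, that is
\begin{equation}\label{single}
A_w(t)=A_w(t')\exp\Big(-i|A_w(t')|^p\int_{t'}^t\omega_wJ_w^{-\frac p2}\Big).
\end{equation}
We regard \eqref{sys} as a locally Lipschitz differential equation for bounded continuous functions of $X$. By \eqref{van} it \emph{preserves product supports}. By this we mean that if each $A_{jl}$ is supported in a set $\{X'\in E_j,\ X''\in E'_l\}$, then so is the corresponding right-hand side.

We denote by $[\cdot]_p$ the H\"older seminorm of order $p$, and set $\|\cdot\|_{C^p}=\|\cdot\|_{L^\infty}+[\cdot]_p$. Fix $\chi=\chi_k:\R^n\to[0,1]$, radial in $X_y$, supported in $Q$, equal to $1$ on $(1-\delta^4)Q$, and with Lipschitz constant $C\delta^{-4}$. We call $g$ \emph{admissible} if there are a function $g_0$ and $\phi\in\R$ such that $g,g_0$ are supported in $Q'$ and
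$$\|g\|_{C^p}\le N^C,\qquad\|g-g_0\|_{L^\infty}\le N^{-c},\qquad\|g_0\|_{W^{1,\infty}}\preceq1,\qquad\|g_0-e^{i\phi}\chi\|_{L^2}\le C\delta^2.$$
The \emph{nominal mass} $\mu$ of the packet is $\mu_k$ before the splitting. It is $\mu_k/2=\mu_{k+1}$ on each branch and after the merging. In the next two lemmas we write $I_v=[t^-,t^+]$.

\begin{lemma}[Collisions]\label{coll}
Assume that at time $t^-$ each incoming carrier of a collision has amplitude $\sqrt\mu\,g$, where $g$ is supported in $Q$, $\|g\|_{C^p}\preceq1$ and $\|g-e^{i\phi}\chi\|_{L^\infty}\le N^{-c}$ for some $\phi$. The remaining data can be chosen so that \eqref{sys} has a solution on $I_v$, supported in $Q'$, with $|A_{jl}|\le C\sqrt\mu$, $\|A_{jl}\|_{C^p}\le N^C$ and $\|A_{11}(t^-)\|_{L^2}\le C\delta\sqrt\mu$. At time $t^+$ each outgoing carrier is an admissible function times the square root of its nominal mass, and each carrier that ends at the collision has $L^2$ norm at most $C\delta\sqrt\mu$.
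\end{lemma}

\begin{proof}
By gauge invariance we may assume that the phases $\phi$ vanish. Let $\alpha,\beta$ be as in Lemma \ref{hetero}. At time $t^-$ we take $A_{00}=A_{11}=\sqrt\mu\beta(0)\chi$, and also $A_{01}=\sqrt\mu\chi$ if $w_{01}$ is a partner. Let $\vartheta(t)=\int_{t^-}^t\omega(\mu/J)^{p/2}$. By \eqref{D} and \eqref{off} we have $\vartheta(t^+)=D+O(N^{-c})$. By homogeneity the functions
$$\sqrt\mu\,\chi\,\alpha(\chi^p\vartheta(t)),\qquad\sqrt\mu\,\chi\,\beta(\chi^p\vartheta(t))$$
would solve \eqref{sys} if the four labels were equal. Their Lipschitz constants are $\preceq\sqrt\mu$. The labels actually differ by translations of size at most $CN|t-t_*|/t_*$. Splitting the time integral at $|t-t_*|=t_*N^{-1-\sigma/2}$ and using Lemma \ref{int}, we see that these functions solve \eqref{sys} up to an error $N^{-c}\sqrt\mu$ in $L^1_tL^\infty_X$.

The Gronwall factor is $e^{CD}\le k^C$. By a continuity argument, the solution exists on $I_v$ and stays within $N^{-c}\sqrt\mu$ of the functions above. The same Gronwall estimate, applied to a translate of the solution, gives the H\"older bound. In the axes of the rectangle the supports remain in the product set $[-1,1]^n\subset Q'$. Finally $\chi\in\{0,1\}$ outside a set of measure $C\delta^4$. The assertions at time $t^+$ follow from the values of $|\alpha(D)|$ and $|\beta(D)|$.
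\end{proof}

In a lens we prescribe the outgoing carrier at the \emph{final} time. The packet is then reset to the profile $\chi$, and errors do not accumulate from one vertex to the next. The price is a small incoming wave.

\begin{lemma}[Lenses]\label{lens}
Let $g$ be admissible. On the window of a lens, \eqref{sys} has a solution, supported in the sets $Q_w$, such that for some $\phi'\in\R$
$$A_{10}(t^-)=\sqrt\mu\,g,\qquad A_{11}(t^+)=\sqrt\mu\,e^{i\phi'}\chi,\qquad\|A_{11}(t^-)\|_{L^2}+\|A_{10}(t^+)\|_{L^2}\le C\delta\sqrt\mu.$$
Moreover $|A_{1l}|\preceq\sqrt\mu$, $|A_{0l}|\le2\sqrt M$ and $\|A_{jl}\|_{C^p}\le N^C$.
\end{lemma}

\begin{proof}
We work with amplitudes supported in $\{X'\in E_j,\ X''\in[-4,4]^3\}$, where $E_0=[-4,4]^{r+1}$ and $E_1=\{|X_y|\le2\}\times[-1,1]^{r-1}$. Let $I'=[s-2\tau,s+2\tau]$. Outside $I'$ the two carriers are decoupled from the two needles, by Lemma \ref{sep}. On $I'$ we have $\omega=1$. Since $\tau=sN^{-\sigma}$, on $I'$ the affine map that takes the label of $w_{jl}$ to that of $w_{j,1-l}$ has coefficients within $N^{-c}$ of the identity. Likewise $J_{j0}/J_{j1}=1+O(N^{-c})$ on $I'$.

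\emph{Step 1: the needles alone.} Let $\Theta(X)=\prod\eta(X_j)$. We prescribe $A_{00}=A_{01}=\sqrt M\Theta$ at time $s-2\tau$. Let $a_0^*$ be the physical amplitudes of the solution with these data and without carriers. In the labels, its moduli do not depend on time. By Lemma \ref{int} and the Gronwall inequality, its Lipschitz constant in the labels is at most $C\sqrt M$.

Let $C_*=F_{00}((1,1),0)$, which is real. Taking both amplitudes equal to
$$\sqrt M\,\Theta\exp\Big(-iC_*\Theta^p\int_{s-2\tau}^t(M/J_{00})^{\frac p2}\Big)$$
solves the equations on $I'$ up to an error $N^{-c}\sqrt M$ in $L^1_tL^\infty_X$. Hence $|a^*_{00}-a^*_{01}|\le N^{-c}\tau^{-1/p}$ on $I'$. By \eqref{heavy}, the entries of $\mathcal L(a_0^*)$ satisfy
$$(\Omega,\Gamma)=(\Omega_*,\Gamma_*)|a_{00}^*|^p+O(N^{-c}/\tau).$$
On the supports of the carriers, the $y_1$-label of the needles is $4(t-s)/\tau+O(N^{-c})$, and their other $x'$-labels lie in $[-3,3]$. Recalling \eqref{kappa}, we obtain on these supports, for $t\in I'$,
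\begin{equation}\label{coef}
|\Gamma|\le\kappa+N^{-c}/\tau,\qquad\hbox{and}\qquad(\Omega,\Gamma)=\Big(\frac{\Omega_*}{\Gamma_*},1\Big)\kappa+O(N^{-c}/\tau)\quad\hbox{if }X''\in[-2,2]^3.
\end{equation}
For $t\notin I'$ both coefficients vanish there.

\emph{Step 2: the linear problem.} Set $\psi_l=A_{1l}/\sqrt\mu$. We write the equations of the carriers as
\begin{equation}\label{lin}
i\partial_t\psi_l=\Omega\psi_l+\Gamma_l\,\psi_{1-l}\circ Y_l+G_l.
\end{equation}
Here $Y_l(t)$ is the change of label, $\Gamma_0=(J_{10}/J_{11})^{1/2}\Gamma$, $\Gamma_1=(J_{11}/J_{10})^{1/2}\bar\Gamma$, and
\begin{equation}\label{G}
G_l=\omega\,(J_{1l}/\mu)^{\frac12}\big(F_1(a)-\mathcal L(a_0^*)a_1\big)_l.
\end{equation}
We first regard $G$ as given. We claim that \eqref{lin} has a unique solution with prescribed $\psi_0(t^-)$ and $\psi_1(t^+)$, and that
\begin{equation}\label{bvp}
\|\psi\|_{L^\infty_{t,X}}\le C\delta^{-2}\big(\|\psi_0(t^-)\|_{L^\infty}+\|\psi_1(t^+)\|_{L^\infty}+\|G\|_{L^1_tL^\infty_X}\big).
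\end{equation}
We integrate the equation for $\psi_0$ forward and the one for $\psi_1$ backward. Since $\Omega$ is real, the integrating factors have modulus one. By \eqref{coef} and \eqref{kappa} we have $|\Gamma_l|\le\tilde\kappa(t)$, where $\int\tilde\kappa\le\frac\pi2-\frac\delta2$. Introduce the weights
$$\varpi_0(t)=\sin\Big(\frac\delta4+\int_{t^-}^t\tilde\kappa\Big),\qquad\varpi_1(t)=\cos\Big(\frac\delta4+\int_{t^-}^t\tilde\kappa\Big).$$
They take values in $[\frac\delta8,1]$, and
$$\int_{t^-}^t\tilde\kappa\varpi_1=\varpi_0(t)-\varpi_0(t^-)\le\Big(1-\frac\delta8\Big)\varpi_0(t),\qquad\int_t^{t^+}\tilde\kappa\varpi_0=\varpi_1(t)-\varpi_1(t^+)\le\Big(1-\frac\delta8\Big)\varpi_1(t).$$
So the integral operator has norm at most $1-\frac\delta8$ for the norm $\max_l\sup|\psi_l|/\varpi_l$. This proves the claim.

The same computation applies to H\"older seminorms. Composition with $Y_l$ costs a factor $1+N^{-c}$ on $I'$, which we include in $\tilde\kappa$. The seminorms of $\Omega$ and $\Gamma_l$ on $I'$ are at most $N^C/\tau$. Hence \eqref{bvp} also holds with $[\cdot]_p$ in place of the sup norm in $X$, provided we add $N^C$ times the right-hand side of \eqref{bvp}.

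\emph{Step 3: the nonlinear problem.} We take the data $\psi_0(t^-)=g$ and $\psi_1(t^+)=e^{i\phi'}\chi$. Let $\psi$ lie in a ball of $L^\infty_{t,X}$ of radius $k^C$, large enough to contain twice the solution of \eqref{lin} with $G=0$. On $I_v$ we have $|a_1|\preceq(\lambda/s)^{1/p}$, so that $\int_{I_v}\|a_1\|_{L^\infty}^p\preceq\lambda$. Given $\psi$, we solve the equations of the needles with the data of Step 1. Their Lipschitz constant with respect to $a_0$ is $C/\tau$ on $I'$. By \eqref{heavy} and the Gronwall inequality, two choices $\psi,\psi'$ give
$$\|a_0-a_0'\|_{L^\infty(I'\times\R^n)}\preceq\lambda\|a_1-a_1'\|_{L^\infty(I'\times\R^n)}.$$
The choice $\psi'=0$ corresponds to $a_0'=a_0^*$. In particular $|A_{0l}|\le2\sqrt M$ on $I'$, and hence on $I_v$. Using \eqref{heavy} again, the map $\psi\mapsto G$ defined by \eqref{G} vanishes at $0$ and has Lipschitz constant $\preceq\lambda$ from $L^\infty_{t,X}$ to $L^1_tL^\infty_X$. Since $k^C\lambda\le N^{-c}$, the estimate \eqref{bvp} and the contraction principle give a solution. It satisfies $\|G\|_{L^1_tL^\infty_X}\le N^{-c}$.

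For the H\"older bound, we measure distances in $x$ in the units given by the widths of $w_{10}$ at time $s$. On $I'$, the rays of each of the four waves distort this distance by a bounded factor. The same use of \eqref{heavy} and of the Gronwall inequality, now for differences in space, gives
$$\int_{I_v}[G]_p\,dt\le k^C\lambda\sup_t[\psi]_p+N^C.$$
By the H\"older version of \eqref{bvp}, the iterates stay in a ball of $C^p$ of radius $N^{C'}$. So does their limit. The bound for the needles follows from the Gronwall inequality.

\emph{Step 4: the size of the solution.} Let $\vartheta(t)=\int_{t^-}^t\kappa$ and $g_1=i(g_0\cos\delta-e^{i\phi}\chi)/\sin\delta$. Then $\|g_1\|_{L^2}\le C\delta$ and $\|g_1\|_{W^{1,\infty}}\preceq1$. Set
$$(\tilde\psi_0,\tilde\psi_1)=e^{-i\vartheta\Omega_*/\Gamma_*}\big(g_0\cos\vartheta-ig_1\sin\vartheta,\ g_1\cos\vartheta-ig_0\sin\vartheta\big).$$
Since $\vartheta(t^+)=\frac\pi2-\delta$, we have $\|\tilde\psi_0(t^+)\|_{L^2}\le C\delta$ and $\tilde\psi_1(t^+)=e^{i\phi'}\chi$ for a suitable $\phi'$. We use this $\phi'$ in Step 3. By \eqref{coef}, $\tilde\psi$ solves \eqref{lin} with a source of size $N^{-c}$ in $L^1_tL^\infty_X$. Then \eqref{bvp} gives $|\psi-\tilde\psi|\le N^{-c}$. As $\tilde\psi_1(t^-)=g_1$, the lemma follows.
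\end{proof}

We say that a carrier is \emph{active} between its first and its last vertex. The very first carrier is active before its only vertex.

\begin{proposition}\label{amp}
There are amplitudes $A_w$, supported in $Q_w$, that solve \eqref{sys} and \eqref{single} and satisfy
\begin{equation}\label{reg}
\|A_w(1)\|_{C^p}+\int_1^\infty\|\partial_tA_w\|_{C^p}dt\le N^C,\qquad\sup_t\|A_w\|_{L^2}\le N^{-c},\qquad\int_1^\infty\|a_w\|_{L^\infty}^pdt\le D_w.
\end{equation}
Here $D_w=C\log k$ if $w$ belongs to a collision, and $D_w=C$ otherwise. Outside the windows, $\|A_w(t)\|_{L^2}^2$ equals $(|Q|+o(1))\mu$ for an active carrier. It is at most $C\delta^2\mu_k$ for any other carrier, at most $C\mu_k$ for a partner, and at most $CN^{-\sigma}$ for a needle.
\end{proposition}

\begin{proof}
We give the first carrier the amplitude $\sqrt{\mu_{k_0}}\chi_{k_0}$ at the beginning of the first window. We then treat the vertices in chronological order, by Lemmas \ref{coll} and \ref{lens}. By Lemma \ref{int}, between two windows \eqref{single} changes an active carrier by at most $N^{-c}\sqrt\mu$, and it changes its H\"older norm by a bounded factor. Each incoming carrier of a collision comes from a lens, and $\|\chi_{k-1}-\chi_k\|_{L^2}\le C\delta_k^2$. Hence the hypotheses of the two lemmas are always satisfied. The constants are uniform, because the output of a lens is an exact multiple of $\chi$.

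We extend each amplitude by \eqref{single}, backward from its first window and forward from its last one. For two waves whose tubes overlap, the ratio of the $J_w$ and the Lipschitz constant of the change of label are at most $N^C$. The bound on $\partial_tA_w$ then follows from the equations and Lemma \ref{int}. The other bounds follow from Lemmas \ref{int}, \ref{coll} and \ref{lens}, together with \eqref{D} and \eqref{M}.
\end{proof}

\section{Proof of Theorem \ref{approx}}\label{sec5}

In this section the constants $c,C$ do not depend on $\gamma$. We write $T$ for $T_w$ or for $t_v$. By \eqref{logT}, any factor $N^C$ is smaller than $T^{\gamma^3}$ once $k_0$ is large.

Let $A_w^\sharp$ be the convolution of $A_w$ in $X$ with a smooth, nonnegative, compactly supported mollifier at scale $T^{-\gamma^2}$. We set
$$u_w=\mathcal U_w(t)A^\sharp_w(t),\qquad\tilde u_w=\omega_w\mathcal W_w(t)A_w(t).$$
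By Lemma \ref{sep}, \eqref{sys} and \eqref{single},
\begin{equation}\label{id}
F\Big(\sum_w\tilde u_w\Big)=\sum_w\mathcal W_w(i\partial_tA_w)+\sum_v\mathcal N_v,\qquad\mathcal N_v=\mathbf 1_{I_v\setminus\mathcal O}\Big(F\big(\sum_{j,l=0}^1a_{jl}e^{iS_{jl}}\big)-\sum_{j,l=0}^1F_{jl}(a)e^{iS_{jl}}\Big).
\end{equation}
We first compare $u_w$ with $\tilde u_w$, and then we remove the non-resonant terms $\mathcal N_v$.

\begin{lemma}\label{wkb}
Let $\gamma$ be small, $\nu=\gamma^3$ and $e_w=u_w-\tilde u_w$. Then
\begin{gather*}
\int_1^\infty t^\nu\Big(\|e_w\|_{L^\infty}^p\|e_w\|_{L^2}^{1-p}+\|(i\partial_t+\Delta)u_w-\mathcal W_w(i\partial_tA_w)\|_{L^2}\Big)dt\le T^{-c\gamma^2},\\
\int_1^\infty\omega_w\|u_w\|_{L^\infty}^pdt\le D_w+1,\qquad\int_1^\infty(1-\omega_w)\|u_w\|_{L^\infty}^pdt\le T^{-c\gamma}.
\end{gather*}
\end{lemma}

\begin{proof}
The Fourier transform of $A_w^\sharp$ has $L^1$ norm at most $T^{C\gamma^2}$. Hence $\|u_w\|^p_{L^\infty}\le T^{C\gamma^2}V_w$ at all times. If $\omega_w=0$, then $e_w=u_w$ and $\partial_tA_w=0$. These times are therefore handled by \eqref{off}.

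Assume now that $\omega_w(t)=1$. The widths in $z$ satisfy $|W(0)|\ge N^{-C}T^b$ and $|W(t)|\ge N^{-C}T^{b-\gamma}$. Since $b>\frac12$, we have $|h(t)|\le T^{-c}$ for these beams. The same bound is clear for the other beams. So replacing $\mathcal U_w$ with $\mathcal W_w$ changes a mollified amplitude by at most $T^{-c+C\gamma^2}$ times its $C^p$ norm, both in $L^2_X$ and in $L^\infty_X$. Mollification changes it by at most $CT^{-p\gamma^2}$ times this norm. It follows that
$$\|u_w\|_{L^\infty}^p\le\|a_w\|_{L^\infty}^p+T^{-c}V_w,\qquad\|e_w\|_{L^2}\le N^CT^{-p\gamma^2}.$$
We also have $(i\partial_t+\Delta)u_w=\mathcal U_w(i\partial_tA_w)^\sharp$, and this differs from $\mathcal W_w(i\partial_tA_w)$ by at most $CT^{-p\gamma^2}\|\partial_tA_w\|_{C^p}$ in $L^2$. Since $t^\nu\le T^{2\gamma^3}$, we conclude by \eqref{reg}.
\end{proof}

\begin{lemma}\label{corr}
Let $\gamma$ be small. For each vertex there is a smooth compactly supported function $R_v(t,x)$, which vanishes if $\mathrm{dist}(t,I_v)>1$, such that
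$$\sup_t\|R_v\|_{L^2}+\int\|R_v\|_{L^\infty}^pdt+\int\|(i\partial_t+\Delta)R_v-\mathcal N_v\|_{L^2}dt\le T^{-\gamma}.$$
\end{lemma}

\begin{proof}
The set $I_v\setminus\mathcal O$ is a union of boundedly many intervals. On it we have $|a|\le T^{-1/p+C\gamma}$, and $a(t)$ is supported in a set of measure at most $T^{2/p+C\gamma}$. Thus the natural size of $\mathcal N_v$ is $T^{-1-1/p+C\gamma}$ in $L^\infty$, and $T^{C\gamma}$ in $L^1_tL^2_x$. It suffices to gain a factor $T^{-c\sqrt\gamma}$.

Up to the factor $e^{iS_{00}}$, $\mathcal N_v$ is the value at $(\phi_1,\phi_2)=(P_1-P_0,Z_1-Z_0)$ of a periodic function with Lipschitz constant $C|a|^{1+p}$. We replace this function by its Fej\'er mean of order $T^{\sqrt\gamma}$. The error gains a factor $CT^{-\sqrt\gamma/2}$. We are left with $O(T^{2\sqrt\gamma})$ terms $\epsilon_{jl}F_{jl}(a)e^{iS_{jl}}$, where $0\le\epsilon_{jl}\le1$ and $(j,l)\notin\{0,1\}^2$.

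We claim that $d_{jl}\ge1$ within unit distance of the support of $F_{jl}(a)$. In a collision, the two gradients in \eqref{div} are the sides of the rectangle of velocities times $t_*/2t$. In a lens, $|\nabla_\zeta(Z_1-Z_0)|\ge1$ by \eqref{con} and Lemma \ref{sep}(1). If moreover $j\notin\{0,1\}$, then by \eqref{van} the support lies in the tube of a carrier, where $|\nabla_y(P_1-P_0)|\ge N/4$. This proves the claim.

Again by \eqref{van}, each phase that occurs in $S_{jl}$ is evaluated at bounded labels. Hence on the same set
$$|\nabla S_{jl}|\le T^{C\sqrt\gamma},\qquad|\nabla_{t,x}\nabla S_{jl}|+|\nabla_{t,x}d_{jl}|\le T^{-1+C\sqrt\gamma}.$$
Let $c_{jl}=\epsilon_{jl}F_{jl}(a)/d_{jl}$, extended by zero for $t\notin I_v\setminus\mathcal O$. On $I_v\setminus\mathcal O$ all widths exceed $T^{1/2}$, the amplitudes are $C^p$ in the labels, and $|\partial_tA|+|\partial_t\log J|\le T^{-1+C\gamma}$. So when $(t,x)$ moves by a bounded distance, with $t$ in this set, $c_{jl}$ changes by at most $T^{-p/2+C\sqrt\gamma}$ times the natural size.

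Let $\tilde c_{jl}$ be the mollification of $c_{jl}$ in $(t,x)$ at unit scale, and set $R_v=-\sum\tilde c_{jl}e^{iS_{jl}}$. We have
$$(i\partial_t+\Delta)(\tilde ce^{iS})=\big(-d\tilde c+i\partial_t\tilde c+2i\nabla S\cdot\nabla\tilde c+i\tilde c\Delta S+\Delta\tilde c\big)e^{iS}.$$
At times at distance more than one from the endpoints of $I_v\setminus\mathcal O$, the term $d(\tilde c-c)$ and the last four terms gain a factor $T^{-p/2+C\sqrt\gamma}$. The remaining times have bounded measure and contribute $T^{-1+C\sqrt\gamma}$. Finally $\|R_v\|_{L^2}\le T^{-1+C\sqrt\gamma}$ and $\|R_v\|_{L^\infty}^p\le T^{-1-p+C\sqrt\gamma}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
We fix $\gamma$ as in the two lemmas and define
$$U=\sum_wu_w+\sum_vR_v,\qquad N_*=2N_{k_0}.$$
By \eqref{reg} the series converges uniformly in $L^2$, and $\sup_t\|U\|_{L^2}=o(1)$.

\emph{Proof of \eqref{A1}.} Since $p<1$, we have $\|U\|^p_{L^\infty}\le\sum\|u_w\|^p_{L^\infty}+\sum\|R_v\|^p_{L^\infty}$. The $R_v$, and the times where $\omega_w=0$, contribute $o(1)$ to the time integral. The sum of $D_w+1$ over generation $k$ is $O(k^3)$. If $\omega_w$ does not vanish identically on $[1,t]$, then $T_w\le t^2$, and so $k^4\log k\le C\log t$ by \eqref{logT}. Therefore
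$$\int_1^t\|U\|_{L^\infty}^p\,ds\le o(1)+\frac{C\log t}{\log k_0}.$$

To estimate $F(U)-F(\sum\tilde u_w)$, we add the terms $e_w$ and $R_v$ one at a time and use \eqref{el2} at each step. All partial sums are bounded in $L^2$. Together with \eqref{id} and Lemmas \ref{wkb} and \ref{corr}, this gives
$$\int_1^\infty t^\nu\|i\partial_tU+\Delta U-F(U)\|_{L^2}dt\le C\sum_wT_w^{-c\gamma^2}\le C\sum_{k\ge k_0}k^3e^{-c\gamma^2k^4}=o(1)N_*^{-1}.$$

\emph{Proof of \eqref{A2} and \eqref{A3}.} By \eqref{con}, the Fourier transform of $u_w$ is supported in the set where $2\xi_\zeta-\dot\ell\in[-5,5]^2$, with $\ell$ the line of $w$. By Lemma \ref{sep}(1), waves on different lines are orthogonal in $H^1$. Each line carries a bounded number of waves. The non-conical beams satisfy $|\dot W|\le N^CT^{b-1}$ and $|W(0)|\ge T^{1/2}$. By \eqref{noncon}, they contribute at most $T^{-c}$ to $\|\nabla u_w\|_{L^2}$. If $K_w$ is the $y$-velocity of $w$, then \eqref{con} gives
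$$\|\nabla u_w\|_{L^2}=\big(\tfrac12|K_w|+O(k^C)\big)\|A_w\|_{L^2}+O(T^{-c\gamma^2}).$$

Let $t$ be outside the windows, and let $U^\flat(t)$ be the sum of the $u_w(t)$ over all waves except the active carriers. Generation $k$ has $O(k^3)$ carriers, $O(k^2)$ partners and $O(k^3)$ needles. Proposition \ref{amp} yields
\begin{equation}\label{junk}
\|\nabla U^\flat(t)\|_{L^2}^2\le C\sum_{k\ge k_0}\big(k^3\delta_k^2+k^2\theta_k^2+N_k^{-c}\big)=o(1).
\end{equation}
On a bounded time interval only finitely many windows occur, so we also get $U\in L^\infty_{loc}([1,\infty);H^1)$.

Now let $t=1$, or let $t$ lie in the first part of a generation, at distance more than one from the windows. Then there is a single active carrier $w$, and $U(t)=u_w(t)+U^\flat(t)$. Moreover
$$\|\nabla u_w(t)\|_{L^2}^2=\tfrac14N_k^2\mu_k|Q|+o(1)=\Lambda^2+o(1).$$
The first carrier has frequencies $|(\xi_y,\xi_\zeta)|\le N_{k_0}$. Hence it satisfies $\|\nabla(1-\Pi_{N_*})u_w\|_{L^2}\le2\|\nabla_zu_w\|_{L^2}=o(1)$. This proves \eqref{A2}.

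Each $e^{-it\Delta}u_w(t)$ is constant for $t\ge T_w^{1+\gamma}$, and each $R_v$ vanishes for large $t$. Therefore $e^{-it\Delta}U(t)$ converges in $L^2$ to the sum $U_+$ of these final values. No carrier is active after its last vertex, so \eqref{junk} applies to $U_+$. We get $\|U_+\|_{H^1}=o(1)$, and we conclude by taking $k_0$ large.
\end{proof}

\section{Proof of Theorem \ref{loss}}

Let $U$ be given by Theorem \ref{approx} with a small parameter $\ep'$ in place of $\ep$. In this section $o(1)$ refers to $\ep'\to0$. Let $\mathcal E=i\partial_tU+\Delta U-F(U)$. By \eqref{A2} there are times $s_j\to\infty$ with $\|\nabla U(s_j)\|_{L^2}\le\Lambda+2\ep'$. Let $u_j$ be the solution of NLS with $u_j(s_j)=U(s_j)$. The Gagliardo--Nirenberg inequality reads
\begin{equation}\label{gn}
\|u\|_{L^{p+2}}^{p+2}\le C\|u\|_{L^2}^{p+2-\frac{np}2}\|\nabla u\|_{L^2}^{\frac{np}2}.
\end{equation}
Together with the conservation laws it gives $\|u_j(t)\|_{L^2}\le\ep'$ and $\|\nabla u_j(t)\|_{L^2}\le\Lambda+o(1)$, uniformly in $j$ and $t$.

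We test the equation for $u_j-U$ against $u_j-U$ and use \eqref{el1}. This gives
$$\Big|\frac d{dt}\|u_j-U\|_{L^2}^2\Big|\le C\|U\|_{L^\infty}^p\|u_j-U\|_{L^2}^2+2\|\mathcal E\|_{L^2}\|u_j-U\|_{L^2}.$$
If $C\ep'\le\nu$, then \eqref{A1} and the Gronwall inequality imply
\begin{equation}\label{close}
\|u_j(t)-U(t)\|_{L^2}\le C\int_t^\infty s^\nu\|\mathcal E(s)\|_{L^2}ds,\qquad1\le t\le s_j.
\end{equation}

The sequence $u_j$ is bounded in $L^\infty(\R;H^1)\cap W^{1,\infty}(\R;H^{-1})$. A subsequence converges weakly in $H^1$ at each time, and strongly in $L^2_{loc}(\R\times\R^n)$. The limit $u$ solves NLS and belongs to $L^\infty(\R;H^1)$. Uniqueness holds in this class (see \cite[Chapter 4]{c}), so $u(t+1)=u_\varphi(t)$ with $\varphi=u(1)$. The upper bounds above and \eqref{close} pass to the limit.

By \eqref{close} and \eqref{A3}, $u_\varphi$ scatters in $L^2$ to $\varphi_+=e^{i\Delta}U_+$, and $\|\varphi_+\|_{H^1}\le\ep'$. By \eqref{close}, \eqref{A1} and \eqref{A2},
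$$\|\nabla\varphi\|_{L^2}\ge\|\nabla\Pi_{N_*}U(1)\|_{L^2}-N_*\|u(1)-U(1)\|_{L^2}\ge\Lambda-C\ep'.$$
By \eqref{gn} the potential energy of $u_\varphi$ is $o(1)$, uniformly in time. Conservation of energy then gives $\|\nabla u_\varphi(t)\|_{L^2}=\Lambda+o(1)$ for all $t$. We conclude by taking $\ep'$ small.\qed

\section{Appendix: proof of Lemma \ref{hetero}}

The resonant system is Hamiltonian, and it is invariant under $(j,l)\mapsto(1-j,1-l)$. Hence it preserves the subspace $a_{10}=a_{01}=\alpha$, $a_{00}=a_{11}=\beta$. After the substitution $\phi_1=\xi+\xi'$, $\phi_2=\xi'-\xi$, it takes the form
$$i\dot\alpha=c_p\partial_{\bar\alpha}H,\qquad i\dot\beta=c_p\partial_{\bar\beta}H,\qquad H=\oint|\alpha\cos\xi+\beta\cos\xi'|^{p+2}d\xi d\xi',$$
with $c_p>0$. Both $H$ and $|\alpha|^2+|\beta|^2$ are conserved. By homogeneity it suffices to work on the sphere $|\alpha|^2+|\beta|^2=1$.

Set $I=|\beta|^2$, $\phi=\arg(\beta/\alpha)$ and $\Phi(s)=s^{1+p/2}$. Then $\dot I=c_p\partial_\phi H$, where
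$$H(I,\phi)=\oint\Phi\Big((1-I)\cos^2\xi+I\cos^2\xi'+2\sqrt{I(1-I)}\cos\phi\cos\xi\cos\xi'\Big)d\xi d\xi'.$$
Let $H_0=\oint|\cos\xi|^{p+2}d\xi$. We use three times that $\Phi''\ge c>0$ on $(0,2]$. First, the convexity inequality gives
$$H(I,\tfrac\pi2)\le H_0-cI(1-I).$$
Second, for real $\alpha,\beta$ we have $\alpha\cos\xi+\beta\cos\xi'=\mathrm{Re}\big(e^{i\xi}(\alpha+\beta e^{i(\xi'-\xi)})\big)$. Therefore
$$H(I,0)=H_0\oint\Phi\big(1+2\sqrt{I(1-I)}\cos\xi\big)d\xi\ge H_0+cI(1-I).$$
Third, we differentiate in $\phi$ and symmetrize under $\xi'\mapsto\xi'+\pi$. This gives
$$-\partial_\phi H\ge cI(1-I)\sin\phi\cos\phi,\qquad0\le\phi\le\tfrac\pi2.$$
On the other hand, $H$ is $C^2$ in $(\alpha,\beta)$ and even in each variable. Hence $|\partial_\phi H|\le CI(1-I)$.

It follows that for each $I\in(0,1)$ there is a unique $\phi(I)\in(0,\frac\pi2)$ with $H(I,\phi(I))=H_0$, and that $c\le\phi(I)\le\frac\pi2-c$. Since $H$ is even in $\phi$, the curve $\phi=-\phi(I)$ is invariant under the flow. Along this curve
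$$cI(1-I)\le\dot I\le CI(1-I).$$
The solution that starts from $I=\delta^4/(1+\delta^4)$ therefore reaches $I=\frac12$ and $I=1/(1+\delta^4)$ at times comparable to $|\log\delta|$. We multiply it by a constant of modulus $\sqrt{1+\delta^4}$, so that $\alpha(0)=1$, and we rescale time accordingly. This proves the lemma.\qed

\end{document}
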